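# Construction of Jacobi Polynomials for Spherical Varieties

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The zonal spherical functions of a compact symmetric space are Jacobi polynomials in the sense of Heckman and Opdam [He]. They depend only on a root system with multiplicities. The multiplicities can be varied continuously, and one retains commuting differential operators, Pieri rules, and product formulas for a special value and for the norm ([Op1], [Ch]).

Spherical functions exist for every compact Gelfand pair, that is, for every spherical homogeneous space $G/H$ with $H$ reductive. Here the restricted roots need not form a root system, and no comparable general theory seems to be known. Gindikin and Goodman [GG] worked out dimension formulas for some of these spaces case by case, and offered them as a hint towards a product formula for the $\mathbf c$-function. Van Pruijssen [vP] obtained orthogonal polynomials from several pairs. Bravi and Gandini [BG] studied products of spherical functions for pairs of type $\mathsf A$.

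A second family with free parameters was found by Knop [Kn3], [Kn4]. It consists of the top homogeneous components of the Capelli polynomials of multiplicity free spaces. His theory rests on nine axioms, some of them checked by classification. He asked for a concept covering both his polynomials and those of Heckman and Opdam, and for a conceptual proof of his difference equations.

In this paper we construct one theory for all these cases. To combinatorial data subject to three axioms we attach an explicit commutative algebra of difference operators with free parameters (Theorem 4.3). It has a distinguished basis of *Jacobi polynomials*. They obey Pieri rules, diagonalize commuting differential operators, and satisfy evaluation and norm formulas (Theorems 5.2 and 5.3).

The main result is Theorem 7.1: **the spherical functions of every smooth affine spherical variety are Jacobi polynomials in this sense, with explicit parameters.** This includes all Gelfand pairs of compact connected Lie groups and all multiplicity free spaces. No classification is used. The proof goes through a characterization of our polynomials by their differential and difference equations (Theorem 6.1). In section 8 we recover the families of Heckman–Opdam and of Knop.

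Several ingredients are borrowed. The data and the cut-off arguments are adapted from [Kn3]. Weyl group translates of colors govern the $p$-adic spherical functions of Sakellaridis [Sa], under a combinatorial assumption akin to our axioms; see also [BSV]. Residue conditions as in section 3 go back to Ginzburg, Kapranov and Vasserot [GKV]. The algebra $\mathcal A$ of section 4 is modelled on the quantized Coulomb branches of [BFN], as described by Teleman [Te] and Webster [We]. What we add there is that the axioms exclude elements of negative order, so that the elements of order zero commute.

One part of the classical theory is not obtained. For parameters which do not come from geometry, our scalar product is defined algebraically, and we give no weight function for it.

## 2. Data and axioms

We start from

- a lattice $\Gamma\neq0$ of finite rank;
- a subset $\Sigma$ of some basis of $\Gamma$;
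- a finite group $W\subseteq\operatorname{Aut}\Gamma$ generated by reflections.

Put $\Lambda:=\operatorname{Hom}(\Gamma,\mathbb Z)$, $V:=\Lambda\otimes\mathbb C$, $\mathcal P:=\mathbb C[V]$ and
$$\Lambda_+:=\{\lambda\in\Lambda\mid\omega(\lambda)\ge0\text{ for all }\omega\in\Sigma\}.$$
A non-zero element of $\Gamma$ is *positive* if it is $\ge0$ on $\Lambda_+$, i.e., if it lies in $\mathbb N\Sigma$. A superscript $+$ selects the positive elements of a set. Fix a $W$-invariant positive definite quadratic form $q$ on $\Lambda\otimes\mathbb R$.

Each reflection in $W$ is $s_\alpha z=z-\alpha(z)\alpha^\vee$ with $\alpha^\vee\in\Lambda$ primitive and $\alpha\in\Gamma$. These $\alpha$ form a reduced root system $\Delta$.

**C1** $\quad\Delta=\Delta^+\cup(-\Delta^+)$.

We write $\pi\le\tau$ if $\tau-\pi$ is a non-negative rational combination of positive coroots. A *wall* is a hyperplane $\alpha=j$ with $\alpha\in\Delta^+$, $j\in\mathbb Z$.

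Let $\Phi:=W\Sigma\cup(-W\Sigma)$. An element $\omega\in\Phi$ with $2\omega\in\Delta$ is a *half root*. **Half roots are counted twice** in all sums and products over $\Phi$ or $\Phi^+$.

**C2** $\quad\Phi=\Phi^+\cup(-\Phi^+)$.

**C3** $\quad\ell:=\sum\Phi^+-\sum\Delta^+$ *is $W$-invariant.*

Data satisfying C1–C3 are called *admissible*. Let $w_0$ be the longest element of $W$.

**2.1. Lemma.** *For admissible data and $\mu\in\Lambda_+$ we have $\ell(\mu)\ge0$, with equality if and only if $-w_0\mu\in\Lambda_+$.*

*Proof:* Put $\tau=-w_0\mu$. The sums $\sum_{\Phi^+}|\omega|$ and $\sum_{\Delta^+}\alpha$ take the same values at $\tau$ as at $\mu$, while $\ell(\tau)=-\ell(\mu)$. Hence $2\ell(\mu)=\sum_{\Phi^+}(|\omega(\tau)|-\omega(\tau))$. ∎

A *multiplicity function* is a map $k:\Phi\to\mathbb C$ invariant under $W$ and $-1$. On a half root it has two values, $k_\omega$ and $k'_\omega$, one for each copy. We call $k$ *positive* if all $k_\omega>0$ and all $k'_\omega\ge0$.

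Choose $\rho\in V$, real for real $k$, with $\omega(\rho)=k_\omega$ for $\omega\in\Sigma$. It is unique up to the common kernel of $\Sigma$, and this choice will not matter. We call $k$ *generic* if $\rho$ lies on no wall and the hyperplanes $\omega+k_\omega+j=0$ ($\omega\in\Phi$, $j\in\mathbb Z$) differ from each other and from the walls. This excludes countably many hyperplanes of parameters.

Define $(x)_n$ for $n\in\mathbb Z$ by $(x)_0=1$ and $(x)_{n+1}=(x)_n(x+n)$. Then
$$(-x-n)_n=(-1)^n(x+1)_n,\qquad (x)_{-n}=(-1)^n/(1-x)_n.\tag{1}$$
For $\tau\in\Lambda$ we define rational functions on $V$:
$$B_\tau:=\prod_{\omega\in\Phi^+}(\omega+k_\omega)_{\omega(\tau)},\qquad b_\tau:=\frac{B_\tau}{\prod_{\alpha\in\Delta^+}(\alpha)_{\alpha(\tau)}},\qquad N_\tau:=\prod_{\omega\in\Phi,\ \omega(\tau)>0}(\omega+k_\omega)_{\omega(\tau)}.$$
The $b_\tau$ form a *cocycle*, i.e., $b_{\pi+\tau}(z)=b_\pi(z)b_\tau(z+\pi)$, and $\deg b_\tau=\ell(\tau)$. The quotient $N_\tau/B_\tau$ is always a polynomial. The function $B_\tau$ is one exactly if $\tau\in\Lambda_+$.

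## 3. Difference operators preserving invariants

In this section only C1 is assumed. Put $(T_\tau h)(z):=h(z+\tau)$. A *difference operator* is a finite sum $E=\sum_{\tau\in\Lambda}c_\tau T_\tau$ with $c_\tau\in\mathbb C(V)$. Its *support* is the set of $\tau$ with $c_\tau\ne0$. It is *invariant* if $c_{w\tau}(wz)=c_\tau(z)$ for all $w\in W$.

Let $Y\subset V$ be an irreducible hypersurface with equation $\varepsilon$ and local ring $\mathcal O_Y\subset\mathbb C(V)$. If $Y$ is the wall $\alpha=j$, the *partner* of $\tau$ is
$$\tau':=\tau-(j+\alpha(\tau))\alpha^\vee,\qquad\text{so that}\quad s_\alpha\tau'=\tau+j\alpha^\vee.\tag{2}$$
If $Y$ is not a wall, put $\tau':=\tau$.

We have $z+\pi\in W(z+\tau)$ for all $z\in Y$ if and only if $\pi\in\{\tau,\tau'\}$. Indeed, a single $w$ must work on all of $Y$. If $w\ne1$ then $w$ is a reflection $s_\alpha$, and $\alpha$ is an integer on $Y$ because $\alpha^\vee$ is primitive.

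**3.1. Lemma.** *Let $E=\sum_{\tau\in S}c_\tau T_\tau$ with $S$ finite.*

*a) $E$ preserves $\mathcal P^W$ if and only if it is invariant and $\varepsilon c_\tau,\ c_\tau+c_{\tau'}\in\mathcal O_Y$ for all $Y$ and $\tau$.*

*Assume that this holds.*

*b) If $\tau$ is dominant and $c_{\tau+i\alpha^\vee}=0$ for all $\alpha\in\Delta^+$, $i>0$, then $c_\tau\prod_{\Delta^+}(\alpha)_{\alpha(\tau)}$ is a polynomial.*

*c) Let $\tau\in S$. Suppose that for a dense set of $z\in Y$ the functional $h\mapsto Eh(z)$ on $\mathcal P^W$ is a combination of the evaluations at $z+\pi$, $\pi\in S\setminus\{\tau\}$. Then $c_\tau\in\mathcal O_Y$, and $c_\tau$ vanishes on $Y$ unless $\tau'\in S\setminus\{\tau\}$.*

*Proof:* Let $\mathcal B\subseteq\mathcal O_Y^S$ be the $\mathcal O_Y$-algebra spanned by the vectors $(h(z+\pi))_{\pi\in S}$ with $h\in\mathcal P^W$. We claim that
$$\mathcal B=\{x\mid x_\pi\equiv x_{\pi'}\bmod\varepsilon\text{ whenever }\pi,\pi'\in S\}.$$
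The inclusion $\subseteq$ is clear. Fix $\tau\in S$. For each $\sigma\in S\setminus\{\tau,\tau'\}$, some vector $(h(z+\pi)-h(z+\sigma))_\pi$ is a unit at $\tau$. The product of these is supported on $\{\tau,\tau'\}$ and is a unit at $\tau$. If $\tau'\in S\setminus\{\tau\}$, multiply it by $(q(z+\pi)-q(z+\tau'))_\pi$. The result is supported at $\tau$, with entry $\varepsilon$ times a unit. The vectors so obtained span the right-hand side.

In particular, $E$ is determined by its restriction to $\mathcal P^W$. So it maps invariants to invariant functions exactly if it is invariant. Moreover, all $Eh$ lie in $\mathcal O_Y$ exactly if $\sum c_\pi x_\pi\in\mathcal O_Y$ for all $x\in\mathcal B$. This gives a).

If $c_\tau$ has a pole along $\alpha=j$, then $\tau'\ne\tau$, and both $\tau'$ and $s_\alpha\tau'$ are in the support. In b) this forces $j\le0<j+\alpha(\tau)$, so $\alpha-j$ divides $(\alpha)_{\alpha(\tau)}$.

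In c), the hypothesis shows that $c_\tau x_\tau$ vanishes on $Y$ for every $x\in\mathcal B$ supported at $\tau$. We may always take $x_\tau=\varepsilon$, and we may take $x_\tau=1$ if $\tau'\notin S\setminus\{\tau\}$. ∎

A *top weight* of a non-zero invariant operator is a dominant element of its support on which $q$ is maximal. Part b) applies to it.

## 4. Construction of the commuting operators

In this section and the next, the data are admissible. For $E=\sum c_\tau T_\tau$ put
$$\tilde c_\tau:=c_\tau/b_\tau,\qquad\operatorname{ord}E:=\max_\tau\deg\tilde c_\tau=\max_\tau(\deg c_\tau-\ell(\tau)).$$
The order is subadditive on products. Shifts do not change the top degree part of a rational function, so
$$\operatorname{ord}[E,E']\le\operatorname{ord}E+\operatorname{ord}E'-1.\tag{3}$$

Let $\lambda\in\Lambda_+$. Let $n\ge1$ be the least common multiple of the non-zero values of $\Delta\cup\Phi$ at $\lambda$, and put $x_i:=-\frac in\lambda$. For $0\le i<n$ define
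$$F_i:=\frac{\prod(\omega+j+k_\omega)}{\prod(\alpha+j)}.$$
The products run over those affine functions $\omega+j$ and $\alpha+j$ ($\omega\in\Phi$, $\alpha\in\Delta$, $j\in\mathbb Z$) which vanish at $x_i$ and are negative at $x_{i+1}$. Thus $F_0\cdots F_{n-1}=b_\lambda$.

The affine group $W\ltimes\Lambda$ acts on functions by $(gh)(z)=h(g^{-1}z)$. Let $W_i$ be the stabilizer of $x_i$ in this group, and $W_\lambda$ that of $\lambda$ in $W$. Put
$$J_i:=\frac1{|W_\lambda|}\sum_{g\in W_i}g\circ F_i,\qquad E_\lambda:=J_0J_1\cdots J_{n-1}T_\lambda\big|_{\mathcal P^W}.\tag{4}$$

**4.1. Proposition.** *$E_\lambda=\sum c_\tau T_\tau$ is a difference operator of order $0$ which preserves $\mathcal P^W$. Its support lies in the convex hull of $W\lambda$, and $c_\lambda=b_\lambda$. Each $c_\tau/N_\tau$ is a polynomial in $(z,k)$ divided by a product of equations of walls.*

*Proof:* For $h\in\mathcal P$, the function $J_ih$ is $W_i$-invariant and has at most simple poles along the walls through $x_i$. The reflections in these walls lie in $W_i$, so $J_ih$ is a polynomial. Since $W_0=W$, the operator $E_\lambda$ preserves $\mathcal P^W$.

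Expand (4) as a sum over $(g_0,\dots,g_{n-1})$. Let $u_i:=g_0\cdots g_i$, with linear part $v_i$. Put $p_0:=0$ and $p_{i+1}:=u_ix_{i+1}$. Then also $p_i=u_ix_i$, so $p_{i+1}-p_i=-\frac1nv_i\lambda$. On $\mathcal P^W$ the corresponding term is
$$|W_\lambda|^{-n}\prod_iu_i(F_i)\cdot T_\tau,\qquad\tau=-p_n=\frac1n\sum_iv_i\lambda.$$
Its coefficient has degree $\ell(\lambda)=\ell(\tau)$. We have $\tau=\lambda$ exactly if all $v_i$ fix $\lambda$, i.e., if all $g_i\in W_\lambda$. As $W_\lambda$ fixes each $F_i$, we get $c_\lambda=b_\lambda$.

Finally let $a=\omega+j$ with $0\le j<\omega(\tau)$. Then $a(p_0)\ge0>a(p_n)$, so $a(p_i)\ge0>a(p_{i+1})$ for some $i$. The choice of $n$, applied to $u_i^{-1}a$, forces $a(p_i)=0$. Hence $a+k_\omega$ occurs in the numerator of $u_i(F_i)$. ∎

The $E_\lambda$ are linearly independent for every $k$. Let $\mathcal R=\mathcal R_k$ be their span.

For generic $k$, let $\mathcal A$ be the set of difference operators which preserve $\mathcal P^W$ and for which each $c_\tau$ vanishes along the zeros of $N_\tau$. It is an algebra, because $N_{\pi+\tau}(z)$ divides $N_\pi(z)N_\tau(z+\pi)$. It contains $\mathcal P^W$ and $\mathcal R$.

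**4.2. Lemma.** *Let $k$ be generic and $0\ne E\in\mathcal A$. Then $\operatorname{ord}E\ge0$, with equality if and only if $E\in\mathcal R$.*

*Proof:* Let $\tau$ be a top weight. By Lemma 3.1b), $\tilde c_\tau B_\tau$ is a polynomial, and it is divisible by $N_\tau$. So $\tilde c_\tau$ is a non-zero polynomial and $\operatorname{ord}E\ge0$.

If $\operatorname{ord}E=0$ then $\tilde c_\tau$ is constant. Hence $B_\tau$ is a polynomial and $\tau\in\Lambda_+$. Subtracting $\tilde c_\tau E_\tau$ removes $W\tau$ from the support and adds only shorter vectors. Induction gives $E\in\mathcal R$. The converse follows from Proposition 4.1. ∎

**4.3. Theorem.** *For every $k$, the space $\mathcal R$ is a commutative algebra, and*
$$E_\lambda E_\mu\in E_{\lambda+\mu}+\sum_{\nu<\lambda+\mu}\mathbb CE_\nu.$$
*In particular $\mathcal R\cong\mathbb C[\Lambda_+]$, a polynomial ring over a Laurent polynomial ring.*

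*Proof:* For generic $k$, Lemma 4.2 shows that $E_\lambda E_\mu\in\mathcal R$, and together with (3) that $[E_\lambda,E_\mu]=0$. The shape of the expansion follows from Proposition 4.1 and the cocycle identity. Both statements extend to all $k$ by continuity.

Choose a basis $\eta_i$ of $\Lambda$ dual to a basis containing $\Sigma$. The monomials in the $E_{\eta_i}$ with exponent in $\Lambda_+$ are then unitriangular with respect to the $E_\lambda$. ∎

Next we need a symmetry of the coefficients. Put $\delta:=\prod_{\Delta^+}\alpha$. From (1) we get
$$(-1)^{\ell(\tau)}\frac{b_\tau(z)}{b_\tau(-z-\tau)}=\frac{\delta(z+\tau)}{\delta(z)}\,r_\tau(z),\qquad r_\tau:=\prod_{\omega\in\Phi^+}\frac{(\omega+k_\omega)_{\omega(\tau)}}{(\omega+1-k_\omega)_{\omega(\tau)}}.\tag{5}$$
Again by (1), the product $r_\tau$ may instead be taken over $\{\omega\in\Phi\mid\omega(\tau)>0\}$. So $r_\tau$ is a $W$-equivariant cocycle and equals $\pm N_\tau(z)/N_\tau(-z-\tau)$.

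**4.4. Proposition.** *Every $E\in\mathcal R$ satisfies $\tilde c_\tau(-z-\tau)=\tilde c_\tau(z)$.*

*Proof:* We may assume $k$ generic. Let $E^\dagger$ have the coefficients
$$c^\dagger_\tau(z):=b_\tau(z)\tilde c_\tau(-z-\tau)=(-1)^{\ell(\tau)}\frac{r_\tau(z)}{\delta(z)}\,\psi_\tau(-z-\tau),\qquad\psi_\tau(y):=\delta(-y)c_\tau(y).$$
Then $\operatorname{ord}(E-E^\dagger)<0$. By Lemma 4.2 it suffices to show $E^\dagger\in\mathcal A$. The operator $E^\dagger$ is invariant, and $c_\tau^\dagger/N_\tau$ has poles only along walls. It remains to check Lemma 3.1a) for a wall $Y=\{\alpha=j\}$. Put $s=s_\alpha$.

First we show that $r_{\tau'}=r_\tau$ on $Y$. Let $z\in Y$, $x=z+\tau$ and $\pi=\tau'-\tau$, so that $sx=x+\pi$. The map $\omega\mapsto-s\omega$ permutes the $\omega\in\Phi$ with a given value $p=\omega(\pi)>0$, and by (1)
$$(-s\omega(x)+k_\omega)_p=(-1)^p(\omega(x)+1-k_\omega)_p.$$
So $r_\pi(x)=(-1)^e$ with $e=\sum_{\Phi^+}|\omega(\pi)|$. By C3, $e$ has the parity of $(\sum\Delta^+)(\pi)$, which is even. The cocycle identity gives the claim.

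Now let $z$ vary, and put $y=-z-\tau$ and $y'=-s(z+\tau')$. By (2), $y'$ is the mirror image of $y$ in the wall $-Y-\tau$, and the partner of $\tau$ for that wall is $s\tau'$. By invariance of $E$,
$$c^\dagger_\tau+c^\dagger_{\tau'}=\pm\frac1{\delta(z)}\big[r_\tau(z)\psi_\tau(y)-r_{\tau'}(z)\psi_{s\tau'}(y')\big].$$
Let $j\ne0$. Then $\delta$ is a unit. The functions $\psi_\tau$ and $\psi_{s\tau'}$ have at most simple poles, with opposite residues. Passing from $y$ to $y'$ changes the sign of the residue, so the poles cancel.

Let $j=0$. Then $s\tau'=\tau$, so $\psi_\tau$ has no pole and the bracket vanishes on $Y$. In both cases $c_\tau^\dagger$ has at most a simple pole. ∎

The parameters coming from geometry are not generic. For them we use another description of $\mathcal R$.

**4.5. Theorem.** *Let $k$ be positive. A difference operator $E$ lies in $\mathcal R$ if and only if*

*i) $E$ preserves $\mathcal P^W$ and $\operatorname{ord}E\le0$;*

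*ii) $\tilde c_\tau(-z-\tau)=\tilde c_\tau(z)$ for all $\tau$;*

*iii) $\tilde c_\tau$ has poles only along walls $\alpha=j$ with $j>0$ or $j+\alpha(\tau)<0$.*

*Proof:* For $E=E_\lambda$ only iii) is left to prove. By Proposition 4.1, $\tilde c_\tau$ is a polynomial in $(z,k)$ divided by equations of walls, so we may take $k$ generic. Let $j\le0\le j+\alpha(\tau)$. If $j+\alpha(\tau)=0$ then $\tau'=\tau$ and $c_\tau$ has no pole along $\alpha=j$. Otherwise $b_\tau$ has a simple pole there. In either case $\tilde c_\tau$ has none.

Conversely, let $E\ne0$ satisfy i)–iii), and let $\tau$ be a top weight. Then $\tilde c_\tau B_\tau$ is a polynomial. Since $k$ is positive and $\tau$ is dominant, $B_\tau$ vanishes along no wall with $j>0$. So $\tilde c_\tau$ has no pole there, and by ii) none along a wall with $j+\alpha(\tau)<0$. Thus $\tilde c_\tau$ is a polynomial of degree $\le0$. We conclude as in Lemma 4.2. ∎

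## 5. Jacobi polynomials

Let $k$ be positive. Then $\rho+\Lambda_+$ lies in the open dominant chamber. So the evaluations at its points are linearly independent on $\mathcal P^W$.

**5.1. Lemma.** *For $E\in\mathcal R$ and $\lambda\in\Lambda_+$ there are unique numbers $c_\tau[\lambda]$, almost all zero, with*
$$Eh(\rho+\lambda)=\sum_{\tau:\ \lambda+\tau\in\Lambda_+}c_\tau[\lambda]\,h(\rho+\lambda+\tau)\qquad(h\in\mathcal P^W).$$
*For generic $k$ they equal $c_\tau(\rho+\lambda)$. For $E=E_\mu$ they depend continuously on $k$.*

*Proof:* Let $k$ be generic, so that $\rho+\lambda$ is on no wall. If $\lambda+\tau\notin\Lambda_+$, some $\omega\in\Sigma$ has $0\le\omega(\lambda)<-\omega(\tau)$. The factor $-\omega+k_\omega+\omega(\lambda)$ of $N_\tau$ then vanishes at $\rho+\lambda$. The general case follows by passing to the limit, since the evaluations remain linearly independent. ∎

For $E=E_\lambda$ we have $c_\lambda[0]=b_\lambda(\rho)>0$, and $c_\nu[0]=0$ unless $\nu\le\lambda$. So the following definition makes sense and yields a basis of $\mathcal R$.

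**Definition:** The *Jacobi polynomial* $\varphi_\lambda$, $\lambda\in\Lambda_+$, is the unique element of $\mathcal R$ with
$$(\varphi_\lambda h)(\rho)=h(\rho+\lambda)\qquad\text{for all }h\in\mathcal P^W.$$
Its *monic* multiple is $P_\lambda:=b_\lambda(\rho)\varphi_\lambda\in E_\lambda+\sum_{\nu<\lambda}\mathbb CE_\nu$.

**5.2. Theorem.** *a) (Pieri rule) For $E\in\mathcal R$ we have $E\cdot\varphi_\lambda=\sum_\tau c_\tau[\lambda]\,\varphi_{\lambda+\tau}$.*

*b) For $h\in\mathcal P^W$ define $D_h\varphi_\lambda:=h(\rho+\lambda)\varphi_\lambda$. Then $D_h$ is a differential operator of order $\le\deg h$ on $\mathcal R$.*

*Proof:* Identify $\varphi\in\mathcal R$ with the functional $g\mapsto(\varphi g)(\rho)$ on $\mathcal P^W$. Composing it on the right with $E\in\mathcal R$ is multiplication by $E$, which gives a). Composing it with multiplication by $h$ is $D_h$.

By (3) and Lemma 4.2, an iterated commutator of $h$ with more than $\deg h$ of the $E_\lambda$ vanishes for generic $k$, hence for all $k$. This is b). ∎

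Now let $\ell=0$. Then $\operatorname{ev}(E):=E(1)$ is a constant, so $\operatorname{ev}$ is a character of $\mathcal R$. Let $E^*$ be the conjugate of $E$ by $h(z)\mapsto\overline{h(-\bar z)}$. For generic $k$ this preserves $\mathcal A$ and the order. So it preserves $\mathcal R$, for all positive $k$. Let $\langle\varphi,\varphi'\rangle$ be the coefficient of $\varphi_0=1$ in $\varphi\,\varphi'^*$.

**5.3. Theorem.** *Let $\ell=0$. Then $\operatorname{ev}(P_\lambda)=b_\lambda(\rho)$ and*
$$\langle P_\lambda,P_\mu\rangle=\delta_{\lambda\mu}\,\frac{\prod_{\Phi^+}(\omega(\rho)+k_\omega)_{\omega(\lambda)}\,(\omega(\rho)+1-k_\omega)_{\omega(\lambda)}}{\prod_{\Delta^+}(\alpha(\rho))_{\alpha(\lambda)}\,(\alpha(\rho)+1)_{\alpha(\lambda)}}.$$

*Proof:* The definition of $\varphi_\lambda$ with $h=1$ gives the first formula. For the second we may take $k$ generic. Let $E=E_\mu$, so that $E=\sum_\nu c_\nu(\rho)\varphi_\nu$ with real coefficients. The Pieri rule for $E^*$ and Proposition 4.4 give
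$$\langle\varphi_\lambda,E\rangle=c_\lambda(-\rho-\lambda)=c_\lambda(\rho)\,\frac{b_\lambda(-\rho-\lambda)}{b_\lambda(\rho)}.$$
Hence $\langle P_\lambda,P_\mu\rangle=\delta_{\lambda\mu}\,b_\lambda(\rho)\,b_\lambda(-\rho-\lambda)$. Now apply (1). ∎

## 6. A characterization

Here we assume only C1. We are given $\ell\in\Gamma^W$ and a real $\rho\in V$ with $\omega(\rho)>0$ for all $\omega\in\Sigma$. A statement holds for *general* $\lambda\in\Lambda_+$ if it holds outside the zeros of a non-zero polynomial.

Let $R$ be a commutative algebra with a basis $\zeta_\lambda$, $\lambda\in\Lambda_+$, where $\zeta_0=1$ and $\zeta_\mu\zeta_\lambda=\sum_\nu c_{\mu\lambda}^\nu\zeta_\nu$. We consider five conditions.

**B1** *We have $c_{\mu\lambda}^{\lambda+\mu}\ne0$. For each $\mu$ there is a finite set $S_\mu$ of elements $\le\mu$ such that $c^\nu_{\mu\lambda}=0$ unless $\nu-\lambda\in S_\mu$.*

**B2** *For $h\in\mathcal P^W$, the map $D_h:\zeta_\lambda\mapsto h(\rho+\lambda)\zeta_\lambda$ is a differential operator on $R$.*

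**B3** *There are maps $L_\mu:\mathcal P^W\to\mathcal P^W$ and numbers $d_\lambda\neq0$ with*
$$L_\mu h(\rho+\lambda)=\sum_\nu c^\nu_{\mu\lambda}h(\rho+\nu),\qquad L_\mu h(-\rho-\nu)=(-1)^{\ell(\mu)}\sum_\lambda\frac{d_\lambda}{d_\nu}c^\nu_{\mu\lambda}h(-\rho-\lambda).$$

For general $\lambda$, the points of $\rho+\lambda+S_\mu$ lie in distinct $W$-orbits. By Cramer's rule there are rational functions $c^\mu_\tau$ with $c^\mu_\tau(\rho+\lambda)=c_{\mu\lambda}^{\lambda+\tau}$ for general $\lambda$. Thus $L_\mu=\sum_{\tau\in S_\mu}c^\mu_\tau T_\tau$, and Lemma 3.1 applies.

**B4** *$\deg c^\mu_\tau\le\ell(\mu)$, with equality for $\tau=\mu$.*

**B5** *A $W$-invariant linear form which vanishes on $\{\mu\in\Lambda_+\mid\ell(\mu)\le1\}$ is zero.*

**6.1. Theorem.** *Assume B1–B5. Then the data are admissible and $\ell$ is the form in C3. There is a multiplicity function with $k_\omega=\omega(\rho)$ for $\omega\in\Sigma$ such that $c_\mu^\mu\in\mathbb C^*b_\mu$ for all $\mu$. If it is positive, then $\zeta_\lambda\mapsto\varphi_\lambda$ is an isomorphism of algebras $R\to\mathcal R_k$.*

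The proof fills the rest of this section. Lemmas 6.2–6.5 use only B1–B3.

Take a basis $\eta_i$ as in Theorem 4.3. By B1, the monomials $y^\lambda$ ($\lambda\in\Lambda_+$) in the $\zeta_{\eta_i}$ form a basis of $R$, and $g_\lambda\zeta_\lambda=y^\lambda+\text{lower terms}$ for some $g_\lambda\ne0$. The functions $\gamma_\mu:=g_\mu c^\mu_\mu$ satisfy $\gamma_\mu(\rho+\lambda)=g_{\lambda+\mu}/g_\lambda$ for general $\lambda$. Hence they extend to a cocycle $\gamma_\tau$, $\tau\in\Lambda$.

The functions $\hat c^\mu_\tau:=c^\mu_\tau/\gamma_\tau$ describe multiplication by $\zeta_\mu$ in the basis $g_\lambda\zeta_\lambda$. For $z=\rho+\lambda$ with $\lambda$ general, B3 gives
$$c^\mu_\tau(-z-\tau)=(-1)^{\ell(\tau)}\frac{d_\lambda}{d_{\lambda+\tau}}\,c^\mu_\tau(z).\tag{6}$$
In particular $\gamma_\mu$ satisfies this identity, and by the cocycle property so does every $\gamma_\tau$. Therefore
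$$\hat c^\mu_\tau(-z-\tau)=\hat c^\mu_\tau(z).\tag{7}$$

**6.2. Lemma.** *Suppose $\hat c^\mu_\tau$ has a pole along $Y$. Then $Y$ is a wall $\alpha=j$ with $j>0$ or $j+\alpha(\tau)<0$. Moreover, $c^\mu_{\tau+i\alpha^\vee}\ne0$ for some $i>0$.*

*Proof:* Choose $h\in\mathcal P^W$ such that $h(z+\pi)-h(z+\sigma)$ is non-zero for $\pi\ne\sigma$, and is a unit in $\mathcal O_Y$ for $\pi\notin\{\sigma,\sigma'\}$. A linear combination of generators of $\mathcal P^W$ outside countably many proper subspaces will do.

By B2, $D_hy^\lambda=\sum_{\pi\le0}a_\pi(\rho+\lambda)y^{\lambda+\pi}$ with polynomials $a_\pi$ and $a_0=h$. Consider the triangular matrix $A_{\pi\sigma}:=a_{\pi-\sigma}(z+\sigma)$, indexed by $\Lambda$. Order intervals are finite, so each entry below is given by a finite computation.

Let $Q$ be the unique unitriangular matrix over $\mathbb C(V)$ with $Q^{-1}AQ$ diagonal. At $z=\rho+\lambda$ with $\lambda$ general, $Q_{\pi\sigma}$ is the coefficient of $y^{\lambda+\pi}$ in $g_{\lambda+\sigma}\zeta_{\lambda+\sigma}$. Let $F$ be the constant matrix of multiplication by $\zeta_\mu$ on monomials. Then $C:=Q^{-1}FQ$ has the entries $C_{\pi\sigma}=\hat c^\mu_{\pi-\sigma}(z+\sigma)$.

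There is a unitriangular $Q'$ over $\mathcal O_Y$ such that $A':=Q'^{-1}AQ'$ is block diagonal, with blocks $\{\pi,\pi'\}$. Indeed, the equation $AQ'=Q'A'$ expresses $(A_{\pi\pi}-A_{\sigma\sigma})Q'_{\pi\sigma}-A'_{\pi\sigma}$ through $A$ and entries for shorter intervals. Within a block we solve it with $Q'_{\pi\sigma}=0$, and otherwise with $A'_{\pi\sigma}=0$.

Thus $Q=Q'Q''$ with $Q''$ unitriangular and block diagonal, and $Q''CQ''^{-1}=Q'^{-1}FQ'$ has entries in $\mathcal O_Y$. Its $(\tau,0)$-entry is $\hat c^\mu_\tau$ plus multiples of the $C_{\pi\sigma}$ with
$$\tau\le\pi\in\{\tau,\tau'\},\qquad 0\ge\sigma\in\{0,0'\},\qquad(\pi,\sigma)\ne(\tau,0).$$
One of these must be non-zero. Now (2) gives all assertions. ∎

For a function $m:\mathbb C\to\mathbb Z$ of finite support put $|m|:=\sum_tm(t)$ and $[x]^m_n:=\prod_t(x+t)_n^{m(t)}$. This is a monic rational function of degree $n|m|$. For any fixed $n>0$ it determines $m$. Let $\mathbf 1_t$ be the indicator function of $\{t\}$.

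**6.3. Lemma.** *There are a finite set $\Psi$ of positive primitive elements of $\Gamma$, functions $m_\omega$ with $|m_\omega|>0$, and a character $a$ of $\Lambda$ such that*
$$\gamma_\tau\prod_{\Delta^+}(\alpha)_{\alpha(\tau)}=a(\tau)\prod_{\omega\in\Psi}[\omega]^{m_\omega}_{\omega(\tau)}.\tag{8}$$
*For $\tau\in\Lambda_+$, each factor on the right is a polynomial.*

*Proof:* The left-hand side is a cocycle. The Ore–Sato theorem ([SSM, Appendix], [AP]) says that every cocycle in $\mathbb C(V)^*$ has the form
$$a(\tau)\,\frac{p(z+\tau)}{p(z)}\prod_\omega[\omega]^{m_\omega}_{\omega(\tau)}$$
with $p$ rational and finitely many primitive $\omega\in\Gamma$. By (1), we may assume that no two $\omega$ are proportional and that each takes a positive value on $\Lambda_+$. Factors of $p$ of the form $\omega+t$ with $\omega\in\Gamma$ can be absorbed into the product. Then the displayed factors are pairwise coprime.

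For $\tau\in\Lambda_+$ the cocycle is a polynomial by Lemma 3.1b), hence so is each factor. A factor of degree $0$ must then equal $1$. This removes $p$ and all $\omega$ with $|m_\omega|=0$. For the other $\omega$ we have $|m_\omega|\,\omega\ge0$ on $\Lambda_+$. ∎

Put $m_\omega:=0$ for $\omega\notin\Psi$.

**6.4. Lemma.** *Let $\omega\in\Psi$ and let $\psi\in W\omega$ not be negative. Then $\psi\in\Psi$ and $m_\psi=m_\omega$.*

*Proof:* Write $\omega=w\psi$ and choose $\mu\in\Lambda_+$ with $n:=\psi(\mu)>0$. By invariance, $\hat c^\mu_{w\mu}$ is a non-zero multiple of $w(\gamma_\mu)/\gamma_{w\mu}$.

Suppose a root $\alpha$ is a positive multiple of $\omega$. Then $\alpha$ and $w^{-1}\alpha$ are both positive, so the denominators $(\alpha)_{\alpha(w\mu)}$ cancel in this quotient. Also $c^\mu_{w\mu+i\alpha^\vee}=0$ for $i>0$, since $\mu+iw^{-1}\alpha^\vee>\mu$.

In every case, therefore, the factors of the quotient in the direction $\omega$ make up $[\omega]_n^{m_\psi-m_\omega}$, and this is a polynomial by Lemma 6.2. Thus $|m_\psi|\ge|m_\omega|$ and $\psi\in\Psi$. Exchanging $\omega$ and $\psi$ gives equality, so the polynomial is $1$. ∎

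**6.5. Lemma.** *If $\omega\in\Sigma$ then $m_\omega\ge\mathbf 1_{\omega(\rho)}$.*

*Proof:* Choose $\eta\in\Lambda_+$ with $\omega(\eta)=1$. Lemma 6.3 for $\tau=\eta$ gives $m_\omega\ge0$. We must show that (8) for $\tau=\eta$ vanishes on $Y:=\{\omega=-\omega(\rho)\}$.

The points $-\rho-\nu$ with $\nu\in\Lambda_+$ and $\omega(\nu)=0$ are dense in $Y$, and for them $\nu-\eta\notin\Lambda_+$. By the second formula in B3, Lemma 3.1c) applies to $L_\eta$ and $\tau=\eta$. So $\gamma_\eta\in\mathcal O_Y$. It vanishes on $Y$ unless $Y$ is a wall $\alpha=j$ with $\eta'<\eta$. In that case $j<0<j+\alpha(\eta)$, so $(\alpha)_{\alpha(\eta)}$ vanishes on $Y$. ∎

From (8) and B4 we get
$$\sum_{\psi\in\Psi}|m_\psi|\,\psi-\sum\Delta^+=\ell.\tag{9}$$
For a simple root $\alpha$ with reflection $s$ put $\Psi_s:=\{\psi\in\Psi\mid s\psi\notin\Psi\}$.

**6.6. Lemma.** *There is $\omega\in\Sigma$ with $\Psi_s=\{\omega,-s\omega\}$ and $m_{-s\omega}=m_\omega$. If $\omega$ is a half root then $m_\omega=\mathbf 1_{\omega(\rho)}+\mathbf 1_t$ for some $t$. Otherwise $m_\omega=\mathbf 1_{\omega(\rho)}$.*

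*Proof:* For $\psi\in\Psi_s$, both $\psi$ and $-s\psi$ are positive by Lemma 6.4. Their sum is $\psi(\alpha^\vee)\alpha$, so $\psi(\alpha^\vee)\ge1$. Evaluate (9) at $\alpha^\vee$. The terms from $\Psi\setminus\Psi_s$ cancel, which leaves
$$\sum_{\psi\in\Psi_s}|m_\psi|\,\psi(\alpha^\vee)=2.\tag{10}$$
Since $\alpha\in\mathbb N\Sigma$, some $\omega\in\Sigma$ has $\omega(\alpha^\vee)>0$. It is not a sum of two positive elements, so $s\omega$ is not positive. Thus $\omega\in\Psi_s$.

Suppose $\omega$ is proportional to a positive root. As $\omega$ spans an extremal ray of $\mathbb N\Sigma$, that root is simple, and it must be $\alpha$. Extremality also shows that every $\psi\in\Psi_s$ equals $\omega$. By (10), either $\omega=\alpha$ and $|m_\omega|=1$, or $2\omega=\alpha$ and $|m_\omega|=2$. Now use Lemma 6.5.

Otherwise $\psi:=-s\omega\ne\omega$. Choose $\mu\in\Lambda_+$ with $n:=\psi(\mu)>0$, and let $0\le i<n$. If $\omega(\lambda)=i$ then $\lambda+s\mu\notin\Lambda_+$. By the first formula in B3 and Lemma 3.1c), $c^\mu_{s\mu}$ vanishes on $\omega=\omega(\rho)+i$. Applying $s$, we see that $(\psi+\omega(\rho))_n$ divides $[\psi]_n^{m_\psi}$. So $\psi\in\Psi_s$. Now (10) forces $\Psi_s=\{\omega,\psi\}$ and $|m_\omega|=|m_\psi|=1$. Hence $m_\psi=m_\omega=\mathbf 1_{\omega(\rho)}$. ∎

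*Proof of Theorem 6.1:* Lemmas 6.4 and 6.5 give C2.

Call a $W$-orbit *mixed* if it meets $\Psi$ without being contained in it. A mixed orbit $O$ meets some $\Psi_s$. By Lemma 6.6 it lies in $\Phi$, the orbit $-O$ is mixed with the same function $m$, and $|m|$ is the number of times its elements are counted in $\Phi$.

A positive element of $-W\Sigma$ lies in the negative of a mixed orbit. It follows that $\Phi^+\subseteq\Psi$, and that
$$\ell'':=\sum_{\psi\in\Psi}|m_\psi|\,\psi-\sum\Phi^+$$
is a sum over full $W$-orbits of positive elements. So $\ell':=\ell-\ell''$ is $W$-invariant. By (9), C3 holds with the form $\ell'$.

Let $\mu\in\Lambda_+$ with $\ell(\mu)\le1$. We apply Lemma 2.1 to $\ell'$. If $\ell'(\mu)>0$ then $\ell''(\mu)=0$. If $\ell'(\mu)=0$ then $-w_0\mu\in\Lambda_+$, so $0\le\ell''(-w_0\mu)=-\ell''(\mu)$, and again $\ell''(\mu)=0$. By B5, $\ell''=0$.

Thus $\Psi=\Phi^+$ as sets. An orbit contained in $\Psi$ has $|m|=1$ and contains some $\omega\in\Sigma$, so $m=\mathbf 1_{\omega(\rho)}$ on it. An orbit of half roots meets $\Sigma$ only once, because a simple root in $2\Gamma$ is conjugate to no other simple root. Hence the functions $m_\omega$ define a multiplicity function $k$ as required, and $\gamma_\tau=a(\tau)b_\tau$.

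Let $k$ be positive. By B4, (7) and Lemma 6.2, each $L_\mu$ satisfies the conditions of Theorem 4.5, so $L_\mu\in\mathcal R$. Since $L_\mu h(\rho)=h(\rho+\mu)$, we have $L_\mu=\varphi_\mu$. Finally, B3 and the Pieri rule give $\varphi_\mu\varphi_\lambda=\sum c_{\mu\lambda}^\nu\varphi_\nu$. ∎

## 7. Spherical varieties

Let $G$ be a connected reductive complex group with Borel subgroup $B$. Let $X$ be a smooth affine $G$-variety with an open $B$-orbit $X^0$. Then $\mathbb C[X]=\bigoplus_{\lambda\in\Lambda_+}M_\lambda$, where $M_\lambda$ is simple of highest weight $\lambda$ and dimension $d_\lambda$.

By Luna's slice theorem, $X=G\times^HU$ with $H$ reductive and $U$ an $H$-module [KVS]. Each $M_\lambda$ is homogeneous along the fibres, of a degree $\ell(\lambda)$ which is additive in $\lambda$.

Choose a maximal compact subgroup $K\subset G$ with $K\cap H$ maximal compact in $H$, and a $K\cap H$-invariant Hermitian norm on $U$. Equip $\mathbb C[X]$ with the norm
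$$\|f\|^2:=\int_K\int_U|f(gu)|^2e^{-|u|^2}du\,dg,\qquad\|1\|=1.$$
For an orthonormal basis $f_i$ of $M_\lambda$, the *spherical function* is $\zeta_\lambda:=d_\lambda^{-1}\sum f_i\otimes\bar f_i$. These functions form a basis of the algebra
$$R:=(\mathbb C[X]\otimes\overline{\mathbb C[X]})^K.$$

For $X=G/H$, the value of $\zeta_\lambda$ at $gH$ is $\|gv\|^2=\langle g^*gv,v\rangle$, where $v\in M_\lambda^*$ is an $H$-fixed unit vector. Hence $R\cong\mathbb C[H\backslash G/H]$, and the $\zeta_\lambda$ are the zonal spherical functions of the Gelfand pair $(K,K\cap H)$.

We may and do assume that $X$ is factorial. Indeed, after passing to a finite cover of $G$ we have $\operatorname{Pic}G=0$. Let $H'$ be the commutator group of $H^0$. Then $G\times^{H'}U$ is smooth, affine, factorial, and spherical for $G\times H^0/H'$. Its spherical functions include those of $X$.

Let $\Lambda$ be the lattice generated by $\Lambda_+$ and $\Gamma$ its dual. Let $\Sigma\subset\Gamma$ consist of the orders of vanishing of $B$-eigenfunctions along the $B$-stable prime divisors. By factoriality $\Sigma$ is part of a basis, and it defines $\Lambda_+$ as in section 2. Let $\bar\rho$ be half the sum of the positive roots of $G$. We use three known results (see also [Ti]).

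1. The differences $\lambda+\mu-\nu$ with $M_\nu\subseteq M_\lambda M_\mu$ span the same cone as a system of simple roots of a finite reflection group $W\subseteq\operatorname{Aut}\Lambda$, the little Weyl group ([Br], [Kn1]).
2. The group $W$ lifts to a subgroup of the Weyl group of $G$ which stabilizes $\bar\rho+V$. The eigenvalue on $M_\lambda$, as a function of $\bar\rho+\lambda$, identifies the algebra $\mathcal D(X)^G$ of invariant differential operators with $\mathbb C[\bar\rho+V]^W$. Order corresponds to degree ([Kn2]).
3. Let $P$ be the stabilizer of $X^0$. Then $X^0\cong R_uP\times A$, where $A$ is a torus quotient of a Levi subgroup $L$ of $P$, with character group $\Lambda$ ([BLV]).

The differences in 1. are sums of positive roots of $G$, so they pair non-negatively with dominant weights. Therefore C1 holds, and $M_\nu\subseteq M_\lambda M_\mu$ implies $\nu\le\lambda+\mu$.

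Since $X$ is factorial, it has a nowhere vanishing top form $\Omega$. It is a $G$-eigenvector, say of weight $\chi$. Let $2\rho_P$ be the sum of the roots of $R_uP$. Following [Kn3, §7] we put
$$\rho:=\rho_P+\tfrac12\chi.$$
Evaluate $\Omega$ on the vector fields given by a basis of $\operatorname{Lie}R_uP$ and a lift of a basis of $\operatorname{Lie}A$ to a Cartan subalgebra of $L$. The result is a regular function which vanishes exactly off $X^0$. It is a $B$-eigenfunction of weight $2\rho$. Hence $\rho\in V$, and $2\omega(\rho)$ is a positive integer for $\omega\in\Sigma$.

The orthogonal projection of $\bar\rho$ to $V$ differs from $\rho$ by the projection of $\chi/2$, which is $W$-fixed. So 2. becomes an isomorphism $\mathcal D(X)^G\cong\mathcal P^W$, where $h$ acts on $M_\lambda$ by $h(\rho+\lambda)$. The Euler field along the fibres shows that $\ell\in\Gamma^W$.

For $\omega\in\Sigma$ let $n_\omega$ be the number of coroots of $G$ whose restriction to $V$ is a positive multiple of $\omega$.

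**7.1. Theorem.** *The data $(\Gamma,\Sigma,W)$ of $X$ are admissible, and $\ell$ is the form in C3. There is a positive multiplicity function whose values on $\Sigma$ are*
$$k_\omega=\omega(\rho)\qquad\text{and, for half roots,}\qquad k'_\omega=\tfrac12(n_\omega+1)-\omega(\rho).$$
*The map $\zeta_\lambda\mapsto\varphi_\lambda$ is an isomorphism of algebras $R\to\mathcal R_k$.*

We need the transpose ${}^tD$ of a differential operator with respect to $\Omega$. The next lemma and its proof extend [Kn4, Thm. 2.2].

**7.2. Lemma.** *Transposition acts on $\mathcal D(X)^G=\mathcal P^W$ by $h(z)\mapsto h(-z)$.*

*Proof:* Consider the automorphism $\theta h(z):={}^th(-z)$ of $\mathcal P^W$. It is the identity on the associated graded algebra, hence unipotent.

For $\xi\in\mathfrak g$ we have ${}^t\xi=-\xi-\chi(\xi)$. Take a central element of the enveloping algebra, with Harish-Chandra polynomial $p$, and put $\rho_L:=\bar\rho-\rho_P$. This element yields
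$$h(z)=p(z-\tfrac12\chi+\rho_L),\qquad{}^th(z)=p(-z-\tfrac12\chi-\rho_L).$$
The longest Weyl group element of $L$ fixes $z$ and $\chi$ and negates $\rho_L$. Hence $\theta h=h$. As $\mathcal P^W$ is finite over the algebra of these $h$, the order of $\theta$ is finite. Thus $\theta=1$. ∎

*Proof of Theorem 7.1:* We verify B1–B5. Let $\operatorname{pr}_\nu$ be the projection to $M_\nu$. For orthonormal bases $f_i$ of $M_\mu$ and $e_j$ of $M_\lambda$ we have
$$c^\nu_{\mu\lambda}=\frac1{d_\lambda d_\mu}\sum_{i,j}\|\operatorname{pr}_\nu(f_ie_j)\|^2.\tag{11}$$
This is non-zero exactly if $M_\nu\subseteq M_\lambda M_\mu$, and then $\nu-\lambda$ is a weight of $M_\mu$. So B1 holds. B2 holds because $D_h$ is the restriction to $R$ of the operator $h\otimes1$.

An element of $M_\mu$ has the form $f=\sum a_j\otimes p_j\in(\mathbb C[G]\otimes\mathbb C[U])^H$. Multiplication by $f$ has the adjoint $f^*=\sum\bar a_j\otimes\bar p_j(\partial)$, where $\bar a_j\in\mathbb C[G]$ is complex conjugate to $a_j$ on $K$. This is a differential operator along the fibres, with constant coefficients on each fibre, and homogeneous of order $\ell(\mu)$. As $\Omega$ is constant along the fibres, ${}^t(f^*)=(-1)^{\ell(\mu)}f^*$. For $D\in\mathcal D(X)^G$ define
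$$L_\mu D:=\frac1{d_\mu}\sum_if_i^*Df_i,\qquad\text{so that}\qquad{}^t(L_\mu D)=\frac{(-1)^{\ell(\mu)}}{d_\mu}\sum_if_i\,{}^tD\,f_i^*.$$
Take the trace of the first operator on $M_\lambda$ and of the second on $M_\nu$. By (11) and Lemma 7.2, we get the two formulas of B3.

For B4, note that $0\le c^\nu_{\mu\lambda}\le(L_\mu1)(\rho+\lambda)$ and $\deg L_\mu1\le\ell(\mu)$. So $\deg c^\mu_\tau\le\ell(\mu)$. Let $f_\lambda\in M_\lambda$ be the highest weight vectors, normalized to be $1$ at a fixed point of $X^0$. The map $M_\mu\otimes M_\lambda\to M_{\lambda+\mu}$ is a multiple of an isometry on the Cartan component and zero on its complement. Therefore
$$c^{\lambda+\mu}_{\mu\lambda}=\frac{d_{\lambda+\mu}\|f_{\lambda+\mu}\|^2}{d_\lambda\|f_\lambda\|^2\,d_\mu\|f_\mu\|^2}.\tag{12}$$
Polar coordinates in $U$ give
$$\|f_{\lambda+n\mu}\|^2=(\dim U)_{\ell(\lambda+n\mu)}\int_Z|f_\lambda|^2|f_\mu|^{2n},$$
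where $Z$ is the unit sphere bundle over $K/K\cap H$, or $K/K\cap H$ itself if $U=0$. As $Z$ is compact, the ratio of consecutive integrals has a finite positive limit.

So $c^\mu_\mu(\rho+\lambda+n\mu)$ grows exactly like $n^{\ell(\mu)}$ for general $\lambda$. By Lemma 6.3, $c^\mu_\mu$ is a quotient of products of linear factors, none of which is constant in the direction $\mu$. Hence its degree is $\ell(\mu)$.

By 1., a $W$-invariant linear form defines a grading of $\mathbb C[X]$. This algebra is generated by the $M_\mu$ with $\ell(\mu)\le1$, which gives B5.

Now Theorem 6.1 applies, and it remains to compute $k'_\omega$ for a half root $\omega\in\Sigma$. By (5) and (6), we have an identity of rational functions of $z=\rho+\lambda$:
$$\frac{d_{\lambda+\mu}}{d_\lambda}=\frac{\delta(z+\mu)}{\delta(z)}\,r_\mu(z).\tag{13}$$
Take $\omega(\mu)=1$ and compare the factors which depend only on $x=\omega(z)$. On the right they are
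$$\frac{(x+1)(x+k_\omega)(x+k'_\omega)}{x(x+1-k_\omega)(x+1-k'_\omega)}=1+\frac{2k_\omega+2k'_\omega-1}x+O(x^{-2}).$$
On the left, Weyl's dimension formula gives $n_\omega$ factors of the form $(x+t+1)/(x+t)$. Hence $2k_\omega+2k_\omega'-1=n_\omega$.

Finally we show $k'_\omega\ge0$. If $n_\omega=0$, the pole at $x=0$ must cancel, so $k'_\omega=0$. Otherwise, since $\omega$ is extremal, some simple coroot $\beta^\vee$ of $G$ restricts to $e\omega$ with $e\ge1$. Then $\beta^\vee(2\rho_L)=2-2ek_\omega$.

In the Langlands dual Lie algebra, consider the root spaces of all coroots restricting to $e\omega$. They span a module for the principal $\mathfrak{sl}_2$ of the dual Levi subalgebra (compare [GG]). It has the weight $2-2ek_\omega$, so its dimension is at least $2k_\omega-1$. Thus $n_\omega\ge2k_\omega-1$. ∎

Together with (4) and the Pieri rule, the theorem computes every $c^\nu_{\mu\lambda}$ from $(\Gamma,\Sigma,W,k)$. Some consequences have a closed form.

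**7.3. Corollary.** *a) For $\lambda\in\Lambda_+$,*
$$d_\lambda=\prod_{\Delta^+}\frac{\alpha(\rho+\lambda)}{\alpha(\rho)}\prod_{\Phi^+}\frac{(\omega(\rho)+k_\omega)_{\omega(\lambda)}}{(\omega(\rho)+1-k_\omega)_{\omega(\lambda)}}.$$

*b) There is a character $a$ of $\Lambda$ with $d_\lambda\|f_\lambda\|^2=a(\lambda)b_\lambda(\rho)$.*

*c) If $M_\nu\subseteq M_\lambda M_\mu$, then $\nu-\lambda$ lies in the convex hull of $W\mu$. Conversely, $M_\nu\subseteq M_\lambda M_\mu$ for every $\nu\in\Lambda_+\cap(\lambda+W\mu)$.*

*Proof:* All multiplicities lie in $\frac12\mathbb N$. By (13), Weyl's polynomial is proportional to $\delta\prod_{\Phi^+}(\omega+1-k_\omega)_{2k_\omega-1}$. It does not vanish at $\rho$, so $\omega(\rho)+1-k_\omega\notin\mathbb Z_{\le0}$ for $\omega\in\Phi^+$. Now a) is (13) at $z=\rho$.

Comparing (12) with $P_\lambda P_\mu=P_{\lambda+\mu}+\cdots$ gives b).

The first half of c) follows from Proposition 4.1 and the Pieri rule. For $\tau=\nu-\lambda\in W\mu$, the coefficient of $T_\tau$ in $P_\mu$ is $N_\tau/\prod_{\alpha(\tau)>0}(\alpha)_{\alpha(\tau)}$. Evaluate it at $\rho+\lambda$. The factors coming from $\Phi^+$ and $\Delta^+$ are positive, and those from $-\Delta^+$ are negative. The others are $-(\omega(\rho)+1-k_\omega+i)$ with $\omega\in\Phi^+$, $i\in\mathbb N$. None of them vanishes. ∎

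For $X=G/H$ with the base point in $X^0$, and $f_\lambda$ normalized there, the number $(d_\lambda\|f_\lambda\|^2)^{-1}$ is the squared cosine of the angle between a highest weight vector and an $H$-fixed vector. This is the $\mathbf c$-function, so b) is a formula of Gindikin–Karpelevich type. For multiplicity free spaces, a) is [Kn4, Thm. 4.8].

**Remark:** Let $X=U$. We also get a conceptual proof of [Kn3, Cor. 7.3]. The Capelli polynomial $p_\lambda$ corresponds to the operator $\sum f_if_i^*$, where $f_i$ is an orthonormal basis of $M_\lambda$. The map $L:D\mapsto\sum x_iD\partial_i$ is obtained from $-\sum_{\ell(\mu)=1}d_\mu L_\mu$ by conjugation with transposition, so it is a difference operator.

The symbol map $D\mapsto e^{-|u|^2}(D\otimes1)e^{|u|^2}$ is a bijection $\mathcal D(U)^G\to R$ which sends $p_\lambda$ to $d_\lambda\zeta_\lambda$. It turns $L$ into multiplication by $|u|^2$, and multiplication by $h$ into $e^{-|u|^2}D_he^{|u|^2}$. So $\exp(\operatorname{ad}L)(h)$ is a finite sum and corresponds to $D_h$. It is a difference operator with the eigenfunctions $p_\lambda$.

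## 8. Examples

We first identify the two known families. Take a root system, reduced or not, with weight lattice $\Lambda$, Weyl group $W$ and multiplicities $\kappa>0$. Let $\Sigma$ be dual to the fundamental weights and $\rho=\frac12\sum_{\beta>0}\kappa_\beta\beta$. The elements of $\Phi$ are the coroots $\omega=\beta^\vee$ of the non-multipliable roots. Put $\kappa_{\beta/2}=0$ if $\beta/2$ is not a root.

**8.1. Proposition.** *The Heckman–Opdam polynomials $\zeta_\lambda\in\mathbb C[\Lambda]^W$, normalized by $\zeta_\lambda(1)=1$, correspond to the $\varphi_\lambda$ under an isomorphism of algebras. Here $k_\omega=\kappa_\beta+\frac12\kappa_{\beta/2}$ and $k'_\omega=\frac12(\kappa_{\beta/2}+1)$.*

*Proof:* B1 follows from triangularity and orthogonality, B2 is in [He], and B5 is trivial since $\ell=0$.

The Cherednik operators and $W$ generate a graded Hecke algebra $\mathbb H$ [Op2]. It satisfies $\mathbb H\,\mathbb C[\Lambda]\subseteq\mathbb C[\Lambda]\,\mathbb H$ and $e\mathbb He=\mathcal P^We$, where $e$ is the symmetrizer. So for each $h\in\mathcal P^W$ there is $L_\mu h\in\mathcal P^W$ with
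$$(D_h(\zeta_\mu f))(1)=(D_{L_\mu h}f)(1)\qquad\text{for all }f\in\mathbb C[\Lambda]^W.$$
This is the first formula of B3.

Put $d_\lambda:=\|\zeta_\lambda\|^{-2}$ and $\lambda^*:=-w_0\lambda$. Then $\bar\zeta_\lambda=\zeta_{\lambda^*}$ on the compact torus, so $c^\nu_{\mu\lambda}d_\lambda/d_\nu=c^{\lambda^*}_{\mu\nu^*}$. Since $-\rho-\nu\in W(\rho+\nu^*)$, the second formula follows from the first.

By (6) and the Cauchy–Schwarz inequality, $|c^\mu_\tau(z)c^\mu_\tau(-z-\tau)|\le\max|\zeta_\mu|^2$ at $z=\rho+\lambda$ with $\lambda$ general. Hence $\deg c^\mu_\tau\le0$. Opdam's evaluation formula [Op1] says that $c^\mu_\mu\in\mathbb C^*b_\mu$ for the stated $k$. So B4 holds and Theorem 6.1 applies. ∎

Next take a structure from the tables of [Kn3]. The coroots listed there are primitive, so its $\Delta^+$, $\Phi^+$ and $\ell$ are ours and there are no half roots. Knop's parameters $\rho\in V_0$ are our multiplicity functions. Let $\bar h$ denote the top homogeneous component of a polynomial $h$. Let $p_\lambda$ and $d_\lambda$ be his Capelli polynomials and virtual dimensions.

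**8.2. Proposition.** *For positive $k$ outside countably many hyperplanes, $\bar p_\lambda/d_\lambda\mapsto\varphi_\lambda$ is an isomorphism of algebras $\mathcal P^W\to\mathcal R$.*

*Proof:* Let $h\in\mathcal P^W$, and let $b^h_\tau$ be the coefficients of Knop's difference operator attached to $h$. Put $E:=\sum_{\ell(\tau)=\deg h}b^h_\tau(-z)T_\tau$. By [Kn3, 5.1, 5.8, 6.1, 6.3], $E$ lies in $\mathcal A$ and has order $\le0$. So $E\in\mathcal R$. The top component of his Pieri rule [Kn3, 5.5] reads
$$\bar h\,\frac{\bar p_\lambda}{d_\lambda}=\sum_{\ell(\tau)=\deg h}b^h_\tau(-\rho-\lambda)\,\frac{\bar p_{\lambda+\tau}}{d_{\lambda+\tau}}.$$
By Theorem 5.2a), our map turns multiplication by $\bar h$ into multiplication by $E$. It also sends $1$ to $1$. ∎

We end with three admissible structures which belong to neither family. All have $\ell=0$. Below each we list non-symmetric spaces which realize it; their little Weyl groups can be read off from [BP].

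**Case A:** $\Lambda=\mathbb Z^{2n+1}$, $\ \Sigma=\{z_1-z_2,\dots,z_{2n}-z_{2n+1}\}$

$\Delta^+=\{z_i-z_j\mid i<j,\ j-i\text{ even}\}$

$\Phi^+=\{z_i-z_j\mid i<j,\ j-i\text{ odd}\}$

- $(GL_{n+1}\times GL_n)/GL_n$: $\ k=\frac12$
- $GL_{2n+1}/Sp_{2n}$: $\ k=1$

**Case B:** $\Gamma=\mathbb Z\Sigma$, $\ \Sigma=\{z_1-z_2,\dots,z_n-z_{n+1},\ z_n+z_{n+1}\}$

$\Delta^+=\{z_i\pm z_j\mid i<j\le n,\ j-i\text{ even}\}\cup\{2z_i\mid i\le n\}$

$\Phi^+=\{z_i\pm z_j\mid i<j\le n+1,\ j-i\text{ odd}\}$

- $Spin_{2n+1}/SL_n$ under $Spin_{2n+1}\times\mathbb C^*$: $\ k=1$ for $j\le n$, and $k=\frac12$ for $j=n+1$

**Case C:** $\Lambda=\mathbb Z^3$, $\ \Sigma=\{z_1,z_2,z_3\}$

$\Delta^+=\{z_1+z_2,\ z_1+z_3,\ z_2+z_3\}$, with coroots $(1,1,-1)$, $(1,-1,1)$, $(-1,1,1)$

$\Phi^+=\{z_1,\ z_2,\ z_3,\ z_1+z_2+z_3\}$

- $SL_2^3/SL_2$: $\ k=\frac12$ (compare the genus two polynomials of [AS])
- $Spin_8/G_2$: $\ k=\frac32$

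## References

[AP] Abramov, S., Petkovšek, M.: On the structure of multivariate hypergeometric terms. *Adv. Appl. Math.* **29** (2002), 386–411

[AS] Arthamonov, S., Shakirov, Sh.: Genus two generalization of $A_1$ spherical DAHA. arXiv:1704.02947

[BSV] Ben-Zvi, D., Sakellaridis, Y., Venkatesh, A.: Relative Langlands duality. arXiv:2409.04677

[BFN] Braverman, A., Finkelberg, M., Nakajima, H.: Towards a mathematical definition of Coulomb branches of 3-dimensional $\mathcal N=4$ gauge theories, II. *Adv. Theor. Math. Phys.* **22** (2018), 1071–1147

[BG] Bravi, P., Gandini, J.: On the multiplication of spherical functions of reductive spherical pairs of type A. arXiv:2106.04893

[BP] Bravi, P., Pezzini, G.: The spherical systems of the wonderful reductive subgroups. *J. Lie Theory* **25** (2015), 105–123

[Br] Brion, M.: Vers une généralisation des espaces symétriques. *J. Algebra* **134** (1990), 115–143

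[BLV] Brion, M., Luna, D., Vust, Th.: Espaces homogènes sphériques. *Invent. Math.* **84** (1986), 617–632

[Ch] Cherednik, I.: Inverse Harish-Chandra transform and difference operators. *Internat. Math. Res. Notices* (1997), 733–750

[GG] Gindikin, S., Goodman, R.: Restricted roots and restricted form of Weyl dimension formula for spherical varieties. arXiv:1209.3002

[GKV] Ginzburg, V., Kapranov, M., Vasserot, E.: Residue construction of Hecke algebras. *Adv. Math.* **128** (1997), 1–19

[He] Heckman, G.: Hypergeometric and spherical functions. In: *Harmonic analysis and special functions on symmetric spaces.* San Diego: Academic Press 1994, 1–89

[Kn1] Knop, F.: The asymptotic behavior of invariant collective motion. *Invent. Math.* **116** (1994), 309–328

[Kn2] Knop, F.: A Harish-Chandra homomorphism for reductive group actions. *Ann. of Math.* **140** (1994), 253–288

[Kn3] Knop, F.: Construction of commuting difference operators for multiplicity free spaces. *Selecta Math.* **6** (2000), 443–470

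[Kn4] Knop, F.: Combinatorics and invariant differential operators on multiplicity free spaces. *J. Algebra* **260** (2003), 194–229

[KVS] Knop, F., Van Steirteghem, B.: Classification of smooth affine spherical varieties. *Transform. Groups* **11** (2006), 495–516

[Op1] Opdam, E.: Some applications of hypergeometric shift operators. *Invent. Math.* **98** (1989), 1–18

[Op2] Opdam, E.: Harmonic analysis for certain representations of graded Hecke algebras. *Acta Math.* **175** (1995), 75–121

[vP] van Pruijssen, M.: Multiplicity free induced representations and orthogonal polynomials. arXiv:1405.0796

[Sa] Sakellaridis, Y.: Spherical functions on spherical varieties. *Amer. J. Math.* **135** (2013), 1291–1381

[SSM] Sato, M., Shintani, T., Muro, M.: Theory of prehomogeneous vector spaces (algebraic part). *Nagoya Math. J.* **120** (1990), 1–34

[Te] Teleman, C.: The rôle of Coulomb branches in 2D gauge theory. *J. Eur. Math. Soc.* **23** (2021), 3497–3520

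[Ti] Timashev, D.: *Homogeneous spaces and equivariant embeddings.* Heidelberg: Springer 2011

[We] Webster, B.: Koszul duality between Higgs and Coulomb categories $\mathcal O$. arXiv:1611.06541
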